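# Stabilizability and detectability imply output feedback stabilizability for analytic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear system can be stabilized by output feedback if and only if it is stabilizable and detectable. We prove a counterpart for real analytic nonlinear systems, with no observability, growth or structural assumption. An input-output-to-state stable analytic system is globally stabilizable by output feedback if and only if it is globally stabilizable by state feedback. For arbitrary analytic systems we give necessary and sufficient conditions for local and semiglobal stabilization. The controller is a continuous ordinary differential equation on $\mathbb R^{2n+4}\times S^1$. The local and global separation theorems are both false for $C^\infty$ systems.

## 1. Introduction

Consider the plant
$$\dot x=f(x,u),\qquad y=h(x),\qquad x\in\mathbb R^n,\ u\in\mathbb R^m,\ y\in\mathbb R^l,$$
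with $f(0,0)=0$ and $h(0)=0$. It is *analytic* if $f$ and $h$ are real analytic. The separation problem asks whether stabilizability by state feedback, together with detectability, implies stabilizability from $y$ alone.

### Known results

Xu, Açıkmeşe and Corless [1] prove a separation theorem for incrementally quadratic systems. For a nonlinear feedback law they need a Lipschitz or growth condition. Gokhale et al. [2] prove one for contracting controllers and observers. For general plants, the best results I know are the following.

- **Uniformly observable plants.** Teel and Praly [3] obtain semiglobal stabilization. Global stabilization can fail [4]. Praly and Astolfi [5] obtain it by adding state norm detectability to complete observability.
- **Plants observable for some input.** Coron [6] characterizes local stabilization *in small time* of analytic plants by periodic output feedback. His condition requires distinct states to be distinguishable. Shim and Teel [7] obtain semiglobal *practical* stabilization by sampled feedback.
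- **Analytic plants observable for the zero input.** Andrieu et al. [8] obtain semiglobal stabilization by hybrid feedback, given a rank condition and a locally exponentially stabilizing state feedback.
- **Unobservable plants.** Sontag [9] characterizes regulation of analytic plants by zero-detectability and a controllability condition. His regulator is an abstract dynamical system, not a continuous finite-dimensional feedback. Brivadis et al. [10] give necessary conditions, solve special classes, and describe the problem with singular inputs as open.

### Definitions

Time-invariant controllers on $\mathbb R^d$ cannot give a general theorem, because none stabilizes $\dot x=u$, $y=x^2$ [6, 10]. We allow one angular state. A **clocked output feedback** is
$$\dot z=g(\theta,z,y),\qquad \dot\theta=\omega(\theta,z,y),\qquad u=k(\theta,z,y),\qquad (z,\theta)\in\mathbb R^d\times S^1,$$
where $g,\omega,k$ are continuous and $g(\theta,0,0)=0$, $k(\theta,0,0)=0$. A *clocked state feedback* uses $x$ in place of $y$. Static, dynamic and time-periodic continuous feedbacks are special cases.

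The feedback is locally (globally) **stabilizing** if the circle $\mathcal A=\{x=0,\ z=0\}$ is locally (globally) asymptotically stable. Solutions need not be unique, and stability refers to all of them.

Write $x(t;\xi,u)$ for the plant solution starting at $\xi$. We use the usual comparison classes $\mathcal K_\infty$ and $\mathcal{KL}$.

- The plant is globally (locally) **continuously controllable** if there are $\beta\in\mathcal{KL}$ and a continuous $\mu(\xi,t)$, defined for $t\ge0$ and all (all small) $\xi$, with
$$|x(t;\xi,\mu(\xi,\cdot))|+|\mu(\xi,t)|\le\beta(|\xi|,t).\tag{1}$$
- It is **input-output-to-state stable (IOSS)** if there are $\beta_0\in\mathcal{KL}$ and $\gamma_0\in\mathcal K_\infty$ such that all solutions satisfy
$$|x(t)|\le\beta_0(|x(0)|,t)+\gamma_0\big(\textstyle\sup_{[0,t]}(|u|+|y|)\big).$$
This is the standard nonlinear form of detectability [11]. For linear plants it is ordinary detectability.
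- It is **locally zero-detectable** if there are $\rho>0$ and $\beta_0\in\mathcal{KL}$ such that $|x(t)|\le\beta_0(|x(0)|,t)$ whenever $|x(0)|\le\rho$ and $u=0$, $y=0$ on $[0,t]$.

Two states are **indistinguishable**, written $\xi\sim\xi'$, if every input produces the same output from both for as long as both solutions exist.

### New results

**Theorem 1 (global).** *For an analytic IOSS plant, the following are equivalent.*

*(a) It is globally continuously controllable.*

*(b) It is globally stabilizable by clocked state feedback.*

*(c) It is globally stabilizable by clocked output feedback.*

*In (c) one can take $d=2n+4$.*

For example, every analytic system with a continuous globally stabilizing state feedback vanishing at $0$ can be globally stabilized from the single measurement $y=|x|^2$.

**Theorem 2 (local).** *An analytic plant is locally stabilizable by clocked output feedback if and only if it is locally stabilizable by clocked state feedback and locally zero-detectable.*

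**Theorem 3 (prescribed region).** *Let an analytic plant satisfy the conditions of Theorem 2, and let $X_0\subset\mathbb R^n$ be compact. The following are equivalent.*

*(a) Some locally stabilizing clocked output feedback has a basin containing $X_0\times\{(z_0,\theta_0)\}$ for some $(z_0,\theta_0)$.*

*(b) There is a continuous $\mu:X_0\times[0,\infty)\to\mathbb R^m$ such that $\mu(\xi,\cdot)=\mu(\xi',\cdot)$ whenever $\xi\sim\xi'$, and both $\mu(\xi,t)$ and $x(t;\xi,\mu(\xi,\cdot))$ tend to zero uniformly on $X_0$.*

In particular, suppose that any two distinct states can be distinguished by some input. Then global state feedback stabilizability and local zero-detectability give semiglobal asymptotic stabilization, even if the plant is unobservable for the zero input.

**Theorem 4 (failure for smooth plants).** *There is a forward complete $C^\infty$ plant on $\mathbb R^6$, with $y=|x|^2$, that is globally stabilizable by continuous static state feedback, but for which no clocked output feedback makes $\mathcal A$ Lyapunov stable.*

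IOSS cannot be replaced by zero-detectability in Theorem 1. The plant $\dot x_1=x_2$, $\dot x_2=x_2^3+u$, $y=x_1$ of [4] has finite escape under every continuous output feedback: from large $x_2$ it escapes before $y$ or the controller state has moved appreciably.

Theorems 1–3 are existence results. They give no convergence rates or disturbance gains. The clock speed depends on $z$, and I do not know whether it can always be made constant.

### Method

As in [9], we identify the indistinguishability class of the state with a probing input and then steer that class. The probe (§3) is a version of Sussmann's universal input [12], obtained by a dimension count like that of [13]. The use of a norm estimator to reach a global result follows [5].

Two further steps are needed. First, one cannot in general choose a representative of each class continuously. We instead steer several candidates *one after another*, for durations given by a partition of unity. Dimension theory bounds the number of candidates, and detectability bounds the cost of switching between them (§4). Second, a variable-speed clock turns this procedure into a continuous differential equation that recovers from every initial state (§5).

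## 2. Preliminaries and necessity

We use two converse Lyapunov theorems.

**Fact A** [11, Theorem 1 and §5]. If $f$ is locally Lipschitz, $h$ is $C^1$ and the plant is IOSS, there are a $C^1$ function $V$ with $V(0)=0$ and $\alpha,\sigma_1,\sigma_2\in\mathcal K_\infty$ such that
$$\alpha(|x|)\le V(x),\qquad \nabla V(x)\cdot f(x,u)\le -V(x)+\sigma(u,h(x)),\tag{2}$$
where $\sigma(u,y)=\sigma_1(|u|)+\sigma_2(|y|)$.

**Fact B** [14]. If a compact set is asymptotically stable for a continuous vector field, its basin is open and carries a smooth function $L\ge0$ with compact sublevel sets. This function vanishes exactly on the set and has negative derivative elsewhere. In particular, a $\mathcal{KL}$ estimate holds. (To apply this here, embed $S^1$ in the plane as an attracting circle.)

Until §7 the plant is analytic.

**Lemma 1.** *(a) If two solutions with the same bounded input are indistinguishable at one time, they are indistinguishable at all earlier and later times at which both exist.*

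*(b) If $\xi\not\sim\xi'$ and $a>0$, some piecewise constant input bounded by $a$ produces different outputs at some time in $(0,a)$.*

*Proof.* The argument is classical. Put $f_u=f(\cdot,u)$. Write $\xi\approx\xi'$ if all Lie derivatives $L_{f_{u_1}}\cdots L_{f_{u_j}}h$, $j\ge0$, agree at $\xi$ and $\xi'$. This relation is closed.

Take two solutions with the same constant input that are related at one time. The difference of the values of any such Lie derivative is analytic in $t$ and has zero Taylor series at that time. So $\approx$ is preserved in both time directions by piecewise constant inputs, and by approximation by all bounded inputs. Hence $\approx$ implies $\sim$.

Conversely, suppose no input as in (b) separates the outputs. Differentiating with respect to the durations of the pieces shows that the Lie derivatives agree for small $u_i$. By analyticity they agree for all $u_i$. Thus $\approx$ equals $\sim$, and both claims follow. ∎

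**Necessity in Theorems 1 and 2.** An output feedback is a state feedback. A plant solution with $u=0$, $y=0$ extends to a closed-loop solution with $z=0$. So local output feedback stabilizability implies local zero-detectability.

Next, a stabilizing clocked state feedback yields continuous controllability, locally or globally. Take $L$ from Fact B. On the basin minus $\mathcal A$, approximate $g,\omega,k$ by smooth functions of $(\theta,z,x)$, with error less than $|(x,z)|$ and small enough to keep $\dot L<0$. Keep the old values on $\mathcal A$. The new feedback is continuous and stabilizing.

Its solutions are unique until they reach $\mathcal A$, after which $x,z,u$ remain zero. So the input $\mu(\xi,t)$ generated from $x=\xi$, $z=0$, $\theta=0$ is uniquely determined. It is continuous by the Arzelà–Ascoli theorem, since limits of solutions are solutions. The $\mathcal{KL}$ estimate gives (1).

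**Necessity in Theorem 3.** Replace $g,\omega,k$ by smooth functions of $(t,\theta,z,y)$ within $\epsilon e^{-t}$ of them. Take a sublevel set of $L$ containing $X_0\times\{(z_0,\theta_0)\}$ in its interior. For small $\epsilon$ it remains forward invariant, and $L\to0$ uniformly on it. Solutions are now unique and continuous in the initial state. Indistinguishable states therefore generate the same input, and these inputs satisfy (b).

In §§3–5 we assume (1) and (2) globally and prove (a)⇒(c) of Theorem 1.

## 3. A probe with $2n+2$ measurements

Put $N=2n+2$ and
$$F(a)=a+\max_{|x|,|u|\le a}|f(x,u)|,\qquad \tau(r)=\tfrac12\min\{r,\ r/F(3r)\}<1.$$
If $|\xi|<2r$ and $|u|\le r$, the solution stays in $|x|\le 3r$ for time $2\tau(r)$.

**Lemma 2.** *There are continuous $v:[0,1]\to\mathbb R^m$ and $\phi:[0,1]\to\mathbb R^{N\times l}$, of norm at most $1$ and vanishing at $0$ and $1$, with the following property. Let*
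$$M(\xi,\tau)=\int_0^1\phi(s)\,h\big(x(\tau s;\xi,\tau v(\cdot/\tau))\big)\,ds.$$
*If $|\xi|,|\xi'|\le r$, $0<\tau\le\tau(r)$ and $M(\xi,\tau)=M(\xi',\tau)$, then $\xi\sim\xi'$.*

*Proof.* Let $\mathcal O\subset\mathbb R^{2n+1}$ be the open set of triples $(\xi,\xi',\tau)$ such that $\xi\not\sim\xi'$ and, for some $r$, $|\xi|,|\xi'|<2r$ and $0<\tau<2\tau(r)$.

For $j=1,\dots,N$ we choose $v$ on $I_j=[(j-1)/N,j/N]$, together with the row $\phi_j$, supported in $I_j$. Let
$$J_j(\xi,\xi',\tau)=M_j(\xi,\tau)-M_j(\xi',\tau).$$
This does not depend on later choices. It is analytic on $\mathcal O$, because the right side of $dx/ds=\tau f(x,\tau v(s))$ is analytic in $(x,\tau)$, locally uniformly in $s$.

We arrange that the common zero set of $J_1,\dots,J_j$ is covered by countably many connected analytic submanifolds of $\mathcal O$ of dimension $2n+1-j$. For $j=0$ use the components of $\mathcal O$. For $j=N$ the assertion means that the zero set is empty, which proves the lemma.

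Assume the assertion for $j-1$, and pick one triple in each submanifold. The continuous pairs $(v,\phi_j)$ on $I_j$ that are bounded by $1$ and vanish at the endpoints form a closed convex subset $\mathcal V$ of a Banach space. For a fixed triple, $J_j$ is continuous on $\mathcal V$ and analytic along line segments.

It is not identically zero on $\mathcal V$. By Lemma 1(a), the two states at the start of $I_j$ are distinguishable. By Lemma 1(b) and $L^1$ approximation, some admissible $v$ separates their outputs on $I_j$. Take $\phi_j$ to be the transposed output difference times a small weight that is positive inside $I_j$ and zero at its ends.

So the zero set in $\mathcal V$ is closed and nowhere dense. By Baire's theorem, one choice of $(v,\phi_j)$ makes $J_j$ nonzero at every selected triple. Then $J_j$ is not identically zero on any of the submanifolds.

In a chart of such a submanifold, every zero of $J_j$ has finite order. It therefore lies in one of the hypersurfaces $\{\partial^aJ_j=0,\ \nabla\partial^aJ_j\ne0\}$, where $a$ is a multi-index. The components of these hypersurfaces give the next cover. A zero-dimensional submanifold is its selected point and contains no zero. ∎

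## 4. Steering a class continuously

Put $D=N+2$. Take states $\xi_1,\dots,\xi_D$, times $0=s_0\le\dots\le s_D$, and $\delta\ge0$. Define the **relay input** recursively by
$$u(t)=\min\Big\{1,\frac{\operatorname{dist}(t,\{s_0,\dots,s_D\})}{\delta}\Big\}\;\mu\big(x(s_{j-1};\xi_j,u),\,t-s_{j-1}\big),\qquad s_{j-1}\le t<s_j,$$
and $u(t)=0$ for $t\ge s_D$. For $\delta=0$ the first factor is $1$. Thus stage $j$ steers candidate $j$ from wherever the earlier stages have left it. Stages of length zero have no effect.

**Lemma 3.** *There are $\beta_2\in\mathcal{KL}$ and $\gamma\in\mathcal K_\infty$ with the following property. Let $K$ lie in one indistinguishability class, with $V\le c$ on $K$. Every relay with $\delta=0$ and $\xi_1,\dots,\xi_D\in K$ is well defined. All solutions from $K$ exist on $[0,s_D]$ and have a common output $y$. Along them, the solution of*
$$\dot W=-W+\sigma(u,y),\qquad W(0)=c\tag{3}$$
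*satisfies $V(x(t))\le W(t)\le\beta_2(c,t)$. Moreover $\beta(|x(t)|,0)\le\gamma(c)$, and hence $|u|\le\gamma(c)$.*

*Proof.* First apply $\mu(\xi,\cdot)$ to one state with $V(\xi)\le c$. By (1), $\sigma(u,y)\le\tilde\beta(c,t)$ for a fixed $\tilde\beta\in\mathcal{KL}$. Hence
$$W(t)\le\beta_1(c,t):=e^{-t}c+e^{-t/2}\tilde\beta(c,0)+\tilde\beta(c,t/2).$$
Every other solution from $K$ has the same output while it exists. By (2) it satisfies $V\le W$, so it cannot escape. By Lemma 1(a), the argument can be repeated at each stage, with the current value of $W$ in place of $c$.

Let $B$ be the $D$-fold iterate of $\beta_1(\cdot,0)\ge\mathrm{id}$. The stages cut $[0,t]$ into at most $D$ pieces, one of which has length at least $t/D$. Therefore
$$W(t)\le\beta_2(c,t):=B\big(\beta_1(B(c),t/D)\big).$$
Take $\gamma(c)\ge\beta(\alpha^{-1}(\beta_2(c,0)),0)$. ∎

**Proposition 4.** *For every $\varepsilon\in\mathcal K_\infty$ there are $\kappa\in\mathcal K_\infty$ with $\kappa\ge\mathrm{id}$ and continuous functions $T(r)$, $U(r,q,t)$, $\Phi(r,t)$ of $r>0$, $q\in\mathbb R^N$, $t\ge0$, with these properties.*

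*(i) $T(r)\ge1+1/r$, $|U|\le\kappa(r)$ and $\|\Phi\|\le r$. Also $U=0$ for $t=0$ and for $t\ge T(r)$, and $\Phi=0$ for $t=0$ and for $t\ge1$.*

*(ii) If $|x(0)|,|w(0)|\le r$ and $q(0)=0$, the system*
$$\dot x=f(x,u),\qquad \dot w=-w+\sigma(u,y),\qquad \dot q=\Phi(r,t)y,\qquad u=U(r,q,t)$$
*has a unique solution on $[0,T(r)]$. It satisfies $|w|+|q|<\kappa(r)$ throughout, and $|x|,|w|\le\varepsilon(r)$ at time $T(r)$.*

*Proof.* **Step 1: probing.** For $t\le\tau=\tau(r)$ put $U=\tau v(t/\tau)$ and $\Phi=r\phi(t/\tau)$. Afterwards put $\Phi=0$. During the probe, $V(x)$, $|w|$ and $|q|$ are at most $c(r)$ for some $c\in\mathcal K_\infty$. After it, $q$ is constant and equals $r\tau M(x(0),\tau)$.

Let $Q$ be the set of pairs $p=(r,q)$ that arise in this way from $|x(0)|\le r$. Let $K(p)$ be the set of corresponding states at the end of the probe. By Lemmas 1 and 2, $K(p)$ lies in one class. By compactness, $Q$ is closed in $(0,\infty)\times\mathbb R^N$. Likewise, if $p_k\to p$ in $Q$ and $\xi_k\in K(p_k)$, a subsequence of $\xi_k$ converges to a point of $K(p)$.

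Put $\varepsilon_1=\min\{\varepsilon,\alpha\circ\varepsilon\}$. Choose $\kappa\in\mathcal K_\infty$ and a continuous $S(r)\ge1+1/r$ with
$$\kappa(r)>\max\{r,\ \gamma(c(r)),\ 2\beta_2(c(r),0)\},\qquad \beta_2(c(r),S(r))<\varepsilon_1(r).$$
Such an $S$ exists because a constant works on each compact range of $r$. Put $T=\tau+S$.

Call an input on $[0,S(r)]$ *good for $p=(r,q)$* if $|u|<\kappa(r)$, every solution from $K(p)$ exists on this interval, and along each of them the solution of (3) with $c=c(r)$ satisfies
$$W<\kappa(r)/2,\qquad W(S(r))<\varepsilon_1(r).$$
After the probe we have $|w|\le W$, $V(x)\le W$ and $|q|\le c(r)<\kappa(r)/2$. So a good input gives the bounds in (ii).

**Step 2: nearby candidates suffice.** We claim that each $p\in Q$ has an $\eta>0$ with the following property:

> If $p',p_1,\dots,p_D\in Q$ are within $\eta$ of $p$, $\xi_j\in K(p_j)$ and $0\le\delta\le\eta$, then every relay of total length $S(r')$ is well defined and good for $p'=(r',q')$.

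Otherwise take counterexamples with $\eta\to0$, each with a state $\xi\in K(p')$ witnessing the failure. Pass to a subsequence along which the switching times converge and $\xi,\xi_1,\dots,\xi_D$ converge to points of $K(p)$. Lemma 3 applies to the limiting relay, which has $\delta=0$.

Now use induction over the stages. Suppose the inputs before stage $j$ converge boundedly and almost everywhere. By continuous dependence, far enough along the sequence all $D+1$ solutions exist up to the start of that stage, and their values there converge. By continuity of $\mu$, the inputs during stage $j$ also converge boundedly and almost everywhere.

So the trajectories and $W$ converge uniformly. By (1), the upper limit of $\sup|u|$ is at most $\gamma(c(r))$. The inequalities defining goodness hold strictly in the limit, hence far enough along the sequence. This is a contradiction.

**Step 3: gluing.** Let $\ell(p)>0$ be the supremum of the admissible $\eta\le1$. If $\eta$ is admissible at $p$, then $\eta-|p-\tilde p|$, when positive, is admissible at $\tilde p$. So $\ell$ is $1$-Lipschitz.

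The set $Q\subset\mathbb R^{N+1}$ has covering dimension at most $N+1$. Its cover by the balls of centre $p$ and radius $\ell(p)/4$ therefore has a countable locally finite open refinement $(G_i)$ in which each point lies in at most $N+2=D$ sets [15]. Choose a partition of unity $(\lambda_i)$ with $\operatorname{supp}\lambda_i\subset G_i$, points $p_i\in G_i$, and states $\xi_i\in K(p_i)$. The Lipschitz bound gives $|p-p_i|<\frac23\ell(p)$ for $p\in G_i$.

For $p=(r,q)\in Q$, list the indices $i$ with $p\in G_i$ in increasing order. Let $u_p$ be the relay with candidates $\xi_i$, stage lengths $\lambda_i(p)S(r)$, and $\delta=\ell(p)/2$. Pad with empty stages if necessary. By Step 2, $u_p$ is good for $p$.

The map $(p,t)\mapsto u_p(t)$ is continuous. Indeed, near a given $p$, only indices from the list of $p$ have nonzero weight, so we may use one fixed list. The stage lengths vary continuously. So do the candidates' positions at the switching times, by the induction in Step 2. Finally, the first factor in the relay tends to zero at each switching time.

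Put $U(r,q,t)=u_{(r,q)}(t-\tau(r))$ for $(r,q)\in Q$ and $t\ge\tau(r)$. Put $U=0$ for $t\ge T(r)$. Together with the probe, this defines $U$ continuously on a closed set. Extend it by Tietze's theorem and retract its values radially onto the ball of radius $\kappa(r)$.

Solutions in (ii) are unique because $U$ ignores $q$ during the probe and $q$ is constant afterwards. ∎

## 5. The controller and the proof of Theorem 1

### Comparison functions

Put
$$\psi(a)=F(a)+\frac1{\log(e+1/a)},\qquad H(a)=\int_1^a\frac{\psi(s)}{F(s)}\,ds.$$
Then $\psi\in\mathcal K_\infty$. Since $F(a)=O(a)$ at zero and $\psi\ge F$, the function $H$ is an increasing bijection from $(0,\infty)$ to $\mathbb R$. So $\Gamma_0(a)=H^{-1}(H(a)+6)$ is of class $\mathcal K_\infty$.

Choose $\Gamma\in\mathcal K_\infty$ with $\Gamma\ge\Gamma_0$ and
$$\sigma(u,h(x))\le\Gamma(a)\qquad\text{for }|u|\le a,\ |x|\le\Gamma_0(a).$$
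Set
$$\chi(a)=a+\alpha^{-1}(2a),\qquad \Psi=\psi\circ\chi,\qquad \Theta=\Gamma\circ\chi\circ\Gamma,\qquad \varepsilon(r)=\Theta^{-1}(r/2).$$
Apply Proposition 4 with this $\varepsilon$, and put $\Omega=\Psi\circ\kappa\ge\mathrm{id}$.

### Definition of the controller

Identify $S^1$ with $\mathbb R/3\mathbb Z$, and let $b(s)=6s(1-s)$. For $r>0$ and $2\le\theta\le3$ put
$$s(\theta,r)=\frac{\theta-2}{\Omega(r)}+\Big(T(r)-\frac1{\Omega(r)}\Big)\int_0^{\theta-2}b,\qquad \nu(\theta,r)=\frac1{\partial_\theta s(\theta,r)}.$$
Then $s$ increases from $0$ to $T(r)$. Also $0<\nu\le\Omega(r)$, with equality at $\theta=2$ and $\theta=3$. Put $\nu=\Omega(r)$ for $0\le\theta\le2$, and $\nu(\theta,0)=0$.

The controller state is $z=(w,r,q)\in\mathbb R\times\mathbb R\times\mathbb R^N$. At all times,
$$\dot w=-w+\sigma(u,y),\qquad \dot\theta=\omega:=\nu(\theta,|r|)+\big[\Psi(|w|+|q|)-\Omega(|r|)\big]_+ .$$
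The remaining equations depend on the phase.

- **Erase** ($0\le\theta\le1$): $u=0$, and $\zeta=(r,q)$ obeys
$$\dot\zeta=-\pi\,\omega\,b(\theta)\,(|\zeta|^{-1/2}+|\zeta|^{1/2})\,\zeta,$$
with right side zero at $\zeta=0$.
- **Store** ($1\le\theta\le2$): $u=0$, $\dot q=0$, and $\dot r=\omega\,b(\theta-1)\,\Gamma(\chi(|w|))$.
- **Work** ($2\le\theta\le3$): $\dot r=0$, $u=U(|r|,q,s)$ and $\dot q=\Phi(|r|,s)y$, where $s=s(\theta,|r|)$. If $r=0$, then $u=0$ and $\dot q=0$.

By Proposition 4(i), these functions are continuous at $r=0$ and at the phase boundaries. So this is a clocked output feedback with $d=2n+4$. Note that $\omega\ge0$, with equality only at $z=0$.

The variable $r$ is a guess for the size of the state. The second term in $\omega$ hurries the cycle to its end if the guess proves too small.

### Bounds for arbitrary initial states

Fix a maximal solution, and lift $\theta$ to $\mathbb R$ with $\theta(0)\in[0,3)$. Put $C=V(x(0))+|w(0)|$. By (2), $V(x)\le w+Ce^{-t}$. Define
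$$\Delta(t)=\alpha^{-1}(2Ce^{-t}),\qquad P=\max\{|x|,|w|,\Delta\},\qquad E=\max\{P,|r|,|q|\}.$$
Then
$$P\le\max\{\chi(|w|),\Delta\}.\tag{4}$$

**Lemma 5.** *Let $a>0$ and $P(t_0)\le a$. Suppose that on $[t_0,t_1]$ the clock advances by at most $3$, $|u|\le a$, and $\omega\ge\Psi(|w|)-\psi(a)/2$. Then $P\le\Gamma(a)$ on $[t_0,t_1]$.*

*Proof.* Whenever $|x|>a$, (4) gives $|x|\le\chi(|w|)$, so $\dot\theta\ge\psi(|x|)/2$. At such times $|\dot x|\le F(|x|)$, and hence
$$\frac d{dt}H(|x|)\le\psi(|x|)\le2\dot\theta.$$
Thus $|x|\le\Gamma_0(a)$ throughout. It follows that $\sigma\le\Gamma(a)$, and so $|w|\le\Gamma(a)$. ∎

During erase and store, $u=0$ and $\omega\ge\Psi(|w|)$. On any time interval within these two consecutive phases, therefore,
$$P(t)\le\Gamma(P(t_0))\qquad(t\ge t_0),\tag{5}$$
whatever the values of $r$ and $q$. During work, Lemma 5 applies to any positive $a\ge\max\{P(t_0),\psi^{-1}(2\Omega(|r|))\}$, because such an $a$ is at least $\kappa(|r|)$.

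The other variables are bounded as follows.

- During erase, $|(r,q)|$ does not increase.
- During store, $r$ changes by at most $\sup\Gamma(\chi(|w|))$.
- During work with $r\ne0$, we have $\dot s=\omega/\nu\ge1$. So $\Phi\neq0$ for at most one unit of time, and $q$ changes by at most $|r|\sup|y|$.

Composing these bounds over finitely many phases gives $\Lambda\in\mathcal K_\infty$, independent of the solution, such that
$$E(t)\le\Lambda(E(t_0))\qquad\text{if }t\ge t_0\text{ and }\theta(t)-\theta(t_0)\le6.\tag{6}$$

### Contraction from cycle to cycle

For $k\ge1$, let $t_k'$ and $t_k$ be the first times at which $\theta=3k$ and $\theta=3k+2$, when they exist. Write $r_k=r(t_k)$, $E_k=E(t_k)$ and $\Delta_k=\Delta(t_k')$.

During erase, as long as $\zeta\ne0$,
$$\frac d{dt}\arctan\sqrt{|\zeta|}=-\frac\pi2\,b(\theta)\,\dot\theta .$$
Since $\int_0^1b=1$, a complete erase phase ends with $\zeta=0$. Hence $q(t_k)=0$. By the mean value theorem, $r_k=\Gamma(\chi(|w(t_k^*)|))$ for some $t_k^*\in[t_k',t_k]$. Applying (4) at $t_k^*$, and then (5), gives
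$$E_k\le\max\{r_k,\Gamma(\Delta_k)\},\qquad r_k\le\Theta(P(t_k')).\tag{7}$$

Suppose $t_{k+1}$ exists. There are two cases.

*Case 1: $r_k>\Gamma(\Delta_k)$.* By (7), $|x(t_k)|,|w(t_k)|\le r_k$. While $|w|+|q|<\kappa(r_k)$, we have $\omega=\nu$ and $s=t-t_k$. The solution then coincides with that of Proposition 4(ii), so this strict inequality persists through the work phase. Consequently $P(t_{k+1}')\le\max\{\varepsilon(r_k),\Delta_k\}$. By (7),
$$E_{k+1}\le\max\{r_k/2,\ \Theta(\Delta_k)\}.$$

*Case 2: $r_k\le\Gamma(\Delta_k)$.* By (6) and (7), $E_{k+1}\le\Lambda(\Gamma(\Delta_k))$.

In both cases, with $\Lambda_1=\Theta+\Lambda\circ\Gamma$,
$$E_{k+1}\le\max\{E_k/2,\ \Lambda_1(\Delta_k)\}.\tag{8}$$

### Conclusion

Since $\Delta_k\le E(0)$, inequalities (6) and (8) give
$$E(t)\le\Lambda_2(E(0))\tag{9}$$
on the whole interval of existence, for a fixed $\Lambda_2\in\mathcal K_\infty$. So every solution is bounded on $\mathbb R^{n+d}\times S^1$ and exists for all time. Moreover $E(0)\to0$ as $(x(0),z(0))\to0$, so $\mathcal A$ is Lyapunov stable.

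If $\theta\to\infty$, then $t_k'\to\infty$ because $\omega$ is bounded. Hence $\Delta_k\to0$, and (8) and (6) give $E(t)\to0$.

If $\theta$ is bounded, then $\dot\theta=\omega$ is nonnegative, integrable and uniformly continuous, so it tends to zero. As $\omega$ vanishes only at $z=0$, we get $z\to0$. Then $x\to0$ by (4). This proves Theorem 1. ∎

## 6. Sufficiency in Theorems 2 and 3

**Proof of Theorem 2.** By §2, (1) holds for small $\xi$. We show that (2) holds for $|x|\le\rho$, where $\rho$ and $\beta_0$ come from local zero-detectability.

Consider the proper $C^1$ output $\tilde h(x)=\big(h(x),[|x|^2-\rho^2]_+^2\big)$. Let $\gamma_1(a)$ be the supremum of $|x(t)|-\beta_0(|x(0)|,t)$ over all $t$ and all solutions with $|u|,|\tilde h(x)|\le a$ on $[0,t]$. It is finite and nondecreasing.

We claim that $\gamma_1(a)\to0$ as $a\to0$. Otherwise there are solution segments with $a\to0$ for which the difference is at least some $\epsilon>0$. Fix $T_0$ with $\beta_0(\rho,T_0)<\epsilon$. By the Arzelà–Ascoli theorem, pieces of bounded length have subsequences converging to solutions with $u=0$, $y=0$ and $|x|\le\rho$.

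If infinitely many segments have length at most $T_0$, their limit contradicts zero-detectability. Otherwise, their last $T_0$ time units give a limit with $|x(T_0)|\ge\epsilon$, which also contradicts it. This proves the claim.

So the plant with output $\tilde h$ is IOSS. Since $|\tilde h|=|h|$ on $|x|\le\rho$, Fact A gives (2) there.

All bounds in §4 tend to zero with $c$ or $r$. For small $r_0$ and $r\le r_0$, they keep the solutions in the region where (1) and (2) hold. Thus Proposition 4 holds for $r\le r_0$. For $r>r_0$, give $T,U,\Phi$ their values at $r_0$. This preserves (i).

Build the controller of §5. Its analysis is valid while $|x|<\rho$ and $|r|<r_0$. By (9), these inequalities persist when the initial state is small. Stability and convergence follow as before. ∎

**Proof of Theorem 3.** Assume (b). Start with the local controller just constructed. We change it only for $|r|>r_0$, so a fixed neighbourhood of $\mathcal A$ remains in the basin. Choose $R>r_0$ with $|\xi|\le R$ on $X_0$, and let $\epsilon>0$ be small.

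Under $\mu(\xi,\cdot)$, both $x$ and the solution of $\dot w=-w+\sigma(u,y)$, $w(0)=0$, tend to zero uniformly on $X_0$. Choose $S\ge1+1/R$ such that $|x|,|w|<\epsilon/2$ at time $S$. Precede this input by a probe of length $\tau\le\tau(R)$, and taper it continuously to zero at both ends. If the probe and the tapers are short enough, continuous dependence gives $|x|,|w|<\epsilon$ at time $\tau+S$.

By Lemma 2, $\mu$ is constant on the fibres of $\xi\mapsto q=R\tau M(\xi,\tau)$. Since $X_0$ is compact, $\mu$ is a continuous function of $(q,t)$. This defines a work phase for $r=R$. Enlarge $\kappa$ beyond $r_0$ so that $\kappa(R)$ exceeds $|u|$ and $|w|+|q|$ along these solutions. Extend $T,U,\Phi$ to all arguments subject to (i), using Tietze's theorem.

Initialize at $\theta=2$ and $(w,r,q)=(0,R,0)$. The work phase ends with $|x|,|w|<\epsilon$. Reset the time origin there. By (5), $x$ and $w$ remain small during erase.

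If erase ends, then $r=0$ and $q=0$, so for small $\epsilon$ the state is in the local basin. If it never ends, the argument for bounded $\theta$ in §5 gives $(x,z)\to0$. ∎

## 7. Proof of Theorem 4

This section uses its own notation. Let $x=(b,c)\in\mathbb R^3\times\mathbb R^3$ and $u\in\mathbb R^3$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small constant $0<\epsilon\le1/18$, put $\lambda=e^{-1/|x|^2}$ and $\eta=\epsilon|x|^2$. The plant is
$$\dot b=\lambda\,\chi\Big(\frac{|u|}{2|x|}\Big)u,\qquad \dot c=\lambda\Big(1-2\chi\Big(\frac{|b-c|}{\eta}\Big)\Big)c,\qquad y=|x|^2,$$
with $f=0$ at $x=0$. The flat factor $\lambda$ makes $f$ smooth. The plant is forward complete because $|f|\le5|x|$, and IOSS because $|x|=\sqrt y$.

**State feedback.** Put $e=b-c$ and
$$u=\big(1-2\chi(|e|/\eta)\big)c-\frac{|x|\,e}{\max\{|e|,\eta\}},\qquad u(0)=0.$$
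Then $|u|\le2|x|$, so $u$ is continuous and $\dot e=-\lambda|x|e/\max\{|e|,\eta\}$.

Consider $|c|+2|e|$ at $x\neq0$. Where $|e|\ge\eta$, its derivative is at most $\lambda(|c|-2|x|)<0$. Where $|e|\le\eta$, its derivative is $-\lambda(|c|+2|x||e|/\eta)<0$. So the feedback is globally stabilizing.

**Output feedback.** Suppose a clocked output feedback makes $\mathcal A$ stable. Choose $\rho>0$ such that all solutions starting with $b=0$, $|c|=\rho$, $z=0$, $\theta=0$ keep $|(x,z)|<1$.

Form an auxiliary closed loop by replacing $c$ with a scalar $a$, where $\dot a=\lambda a$ and $|x|^2=|b|^2+a^2$. Take a solution starting with $b=0$, $a=\rho$, $z=0$, $\theta=0$. Since $\dot a\ge e^{-1/\rho^2}a$, there is a first time $t^*$ at which $|(b,a,z)|=1$.

Say that a unit vector $v$ is *hit* if $|b-av|<2\eta$ at some time in $[0,t^*]$. If $v$ is not hit, then $c=av$ gives a solution of the true closed loop that reaches $|(x,z)|=1$. So every unit vector must be hit.

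Use $s=\log a\le0$ as time, and put $p=b/a$. Then
$$|dp/ds|\le|p|+4|x|/a\le5|p|+4.$$
At a hit, $|x|\le2a+2\epsilon|x|^2$, so $|x|\le3a$. Therefore $|p-v|\le18\epsilon a$ and $|p|\le2$. By Grönwall's inequality, $|dp/ds|$ is bounded by an absolute constant for one unit of $s$ after any hit.

For $j\ge0$, divide $[-j-1,-j]$ into $\lceil e^j/\epsilon\rceil$ equal intervals. The directions hit during one interval form a set of diameter $O(\epsilon e^{-j})$, and hence of area $O(\epsilon^2e^{-2j})$. The total area hit is thus at most
$$\sum_{j\ge0}O(\epsilon e^{-j})=O(\epsilon).$$
The constant is independent of $\rho$ and of the controller. For small $\epsilon$ this area is less than $4\pi$, a contradiction. ∎

## 8. Application to incrementally quadratic systems

Consider the disturbance-free plant of [1],
$$\dot x=Ax+Bu+Ep(C_qx),\qquad y=Cx,$$
with $p$ analytic and $p(0)=0$. The observer inequality in [1, Theorem 1] gives an observer vector field $\hat f$ with $\hat f(0,0,0)=0$, a matrix $P_1\succ0$, and $a>0$ such that
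$$2e^\top P_1\big(f(x,u)-\hat f(\hat x,u,Cx)\big)\le-a\,e^\top P_1e,\qquad e=x-\hat x,$$
for all $x,\hat x,u$. Set $\hat x=0$ and $V=x^\top P_1x$. Young's inequality gives
$$\dot V\le-\tfrac a2V+\tfrac2a\,\hat f(0,u,y)^\top P_1\hat f(0,u,y),$$
so the plant is IOSS.

By Theorem 1, the observer inequality and *any* globally stabilizing continuous state feedback vanishing at zero imply global stabilizability by clocked output feedback. Neither the condition $M_{24}\prec0$ of [1], which forces $p$ to be globally Lipschitz, nor a growth condition is needed.
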